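\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\df}[1]{\textbf{\emph{#1}}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Embedding $4$-manifolds in $5$-space is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of deciding whether a closed orientable
$4$-manifold embeds in $\R^5$. For every other Euclidean space the
smooth version of this question has a simple answer, in terms of the
second Stiefel--Whitney class and the signature.

We show that for $\R^5$ the problem is undecidable, for smooth,
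piecewise linear and topological embeddings alike. This holds even
when the fundamental group of the input is a fixed free abelian group.
\end{abstract}

\section{Introduction}

Since Whitney's embedding theorems, much work in geometric topology
has gone into finding the smallest Euclidean space that contains a
given manifold or complex. A useful answer is a criterion that can be
checked on examples, which leads to the following family of decision
problems.

\begin{framed}
\textsc{Embeddability in $\R^d$}

\textbf{Input:} A finite simplicial complex $K$.

\textbf{Question:} Does $K$ embed in $\R^d$?
\end{framed}

For $d=3$ the problem is decidable~\cite{MSTW} and
NP-hard~\cite{dMRST}. Matou\v{s}ek, Tancer and Wagner~\cite{MTW}
proved that for $d\ge5$ its piecewise linear (PL) version is
undecidable for complexes of dimension $d-1$. Their proof rests on the
unrecognizability of high-dimensional spheres, and hence on the
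triviality problem for groups, and their complexes are not manifolds.
For manifolds, Manin and Weinberger~\cite{MW} showed that smooth
embeddability of $m$-manifolds with boundary in $\R^d$ is undecidable
when $d-m$ is even and $11m\ge10d+1$.

This article deals with closed manifolds of dimension four. A closed
orientable smooth $4$-manifold never embeds in $\R^4$ and always
embeds in $\R^7$ (see~\cite{Fang}). It embeds smoothly in $\R^6$ if
and only if it is spin and has signature zero~\cite{CS,Ruberman}. One
dimension is left.

\begin{framed}
\textsc{$4$-Manifold in $5$-Space}

\textbf{Input:} A triangulation of a closed connected orientable PL
$4$-manifold $M$.

\textbf{Question:} Does $M$ embed in $\R^5$?
\end{framed}

A PL $4$-manifold has a unique compatible smooth structure, so the
question makes sense for smooth embeddings as well as for PL and
topological ones.

The closest earlier work is that of Cochran. He showed that the two
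conditions for $\R^6$ are also sufficient for $\R^5$ for several
classes of fundamental groups~\cite{Cochran1}, and that they are not
sufficient in general~\cite{Cochran2}. To our knowledge, neither an
algorithm nor an undecidability result has been published for this
problem.

A second reason to study it is that the classical undecidability
results about $4$-manifolds come from group theory. Markov's theorem
on the homeomorphism problem~\cite{Markov,FHK} and its recent
refinements~\cite{KLR,DKLR} work because one cannot recognize the
fundamental group of the input. One might therefore hope that
embeddability becomes decidable once the fundamental group is known
and well understood.

\subparagraph*{Our results.} We show that this fails already for free
abelian groups.

\begin{theorem}\label{T:main}
The problem \textsc{$4$-Manifold in $5$-Space} is undecidable, whether
the embedding is required to be smooth, PL, locally flat or only
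topological. Moreover, there is an integer $N$ such that it remains
undecidable for spin manifolds of signature zero with fundamental
group $\Z^N$.
\end{theorem}

The manifolds in the proof all have the same homology groups and all
embed in $\R^6$. They are obtained from one fixed $4$-manifold by
surgery on a single circle. The theorem also implies that embeddings,
when they exist, may have to be extremely complicated.

\begin{corollary}\label{C:size}
There is no computable function $f$ with the following property: if a
triangulated closed $4$-manifold with $s$ simplices and fundamental
group $\Z^N$ has a PL embedding in $\R^5$, then some subdivision of it
with at most $f(s)$ simplices embeds linearly in $\R^5$.
\end{corollary}

The proof of Theorem~\ref{T:main} is a reduction from Hilbert's tenth
problem, which has also been the source of undecidability
in~\cite{CKMVW,MW}. An embedding of $M$ splits $H^1(M)$ into two
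summands, on each of which all fourfold cup products vanish. This kind
of obstruction goes back to Hantzsche~\cite{Hantzsche}, see
also~\cite{Cochran1,Cochran2}. We design an alternating $4$-form for
which such a splitting yields an integer solution of a given system of
equations. We then realize the form by a manifold, using one torus for
each term, in the spirit of Sullivan's realization of $3$-forms by
$3$-manifolds~\cite{Sullivan}.

There are two difficulties. First, the form must have no splittings
other than the intended ones. We ensure this by adding a large generic
form to it. Second, the manifold is built before any solution is
known, yet every solution, however large, has to give a smooth
embedding of this same manifold. For this we show how to insert a
torus into an embedded hypersurface under a weak condition on its four
circles.

\section{Preliminaries}\label{S:prelim}

Manifolds are smooth and oriented unless stated otherwise, and
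cohomology has integer coefficients. We refer to Gompf and
Stipsicz~\cite{GS} for background on surgery and spin structures.

A closed $4$-manifold embeds in $\R^5$ if and only if it embeds in
$S^5$, and we work in $S^5$. A closed connected smooth hypersurface
$M\subset S^5$ cuts the sphere into two compact manifolds $A$ and $B$,
its \df{sides}. We orient $M$ as the boundary of $A$, and $M$ inherits
a spin structure from $S^5$. When a spin manifold is said to embed
\df{as a spin manifold}, its orientation and spin structure are the
induced ones. A loop of $M$ \df{dies} in a side if it is
null-homotopic there.

An embedded circle in a spin $4$-manifold has two homotopy classes of
normal framings. For exactly one of them the spin structure extends
over the trace of the surgery, and the extension is then unique. We
call surgery with this framing \df{spin surgery}. It produces a spin
manifold, and on the fundamental group it has the effect of adding the
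circle as a relator. Homotopic embedded $1$-manifolds in a
$4$-manifold are isotopic, so the result of spin surgery on a finite
family of circles depends only on their free homotopy classes.

Let $e_1,\dots,e_4$ be the standard basis of $\pi_1(T^4)$, where
$T^4=\R^4/\Z^4$. We describe a spin structure on $T^4$ by its
difference $\sigma\in\Hom(\Z^4,\Z/2)$ from the structure given by a
constant framing. A linear circle in a primitive class $e$, with a
constant normal framing, inherits the bounding spin structure exactly
when $\sigma(e)=1$. Throughout the paper, $T^4$ carries the spin
structure
\begin{equation}\label{E:spin}
\sigma(e_1)=\sigma(e_2)=1,\qquad \sigma(e_3)=\sigma(e_4)=0 .
\end{equation}

The \df{cup form} of a closed $4$-manifold $M$ is the alternating
$4$-form on $H^1(M)$ given by
\[
\mu_M(\alpha_1,\alpha_2,\alpha_3,\alpha_4)
=\langle\alpha_1\cup\alpha_2\cup\alpha_3\cup\alpha_4,[M]\rangle .
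\]
A subgroup or subspace is \df{isotropic} for a form if the restriction
of the form to it is zero. If $\Gamma$ is a finitely generated free
abelian group, we regard elements of $\Lambda^4\Gamma$ as $4$-forms on
$\Hom(\Gamma,\Z)$, by
$(g_1\wedge\dots\wedge g_4)(\alpha_1,\dots,\alpha_4)=\det(\alpha_i(g_j))$.

\section{Undecidability result}\label{S:main}

This section contains the proofs of Theorem~\ref{T:main} and
Corollary~\ref{C:size}.

By the theorem of Davis, Putnam, Robinson and
Matiyasevich~\cite{Matiyasevich}, there is a polynomial $D$ with
integer coefficients such that no algorithm decides, given $a\in\Z$,
whether $D(x_1,x_2,\dots)=0$ has an integer solution with $x_1=a$. We
introduce a new unknown for each multiplication needed to evaluate
$D$. This turns the question into the solvability over $\Z$ of a
system $I_a$ of $\ell$ equations in unknowns $x_1,\dots,x_k$, each of
the form
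\begin{equation}\label{E:system}
L_1(x)\,L_2(x)=L_3(x),
\end{equation}
where $L_1,L_2,L_3$ are affine functions with integer coefficients.
The last equation is $0\cdot0=x_1-a$. The other equations and the
numbers $k$ and $\ell$ do not depend on $a$.

From $I_a$ we build a $4$-manifold $M_a$ that embeds in $S^5$ exactly
when $I_a$ has a solution.

\subsection{Building the manifold}\label{S:construction}

The construction has three stages.
\begin{enumerate}
\item We rewrite $I_a$ as a list of conditions saying that two vectors
  of $\Z^2$ are parallel.
\item We encode this list in a $4$-form, and add a generic form to it.
\item We realize the sum as the cup form of a manifold with free
  abelian fundamental group.
\end{enumerate}

\textbf{First stage.} Let $\Gamma_0$ be the free abelian group with
basis $t,b,X_1,\dots,X_k,Y_1,\dots,Y_k$. For an affine function
$L(x)=c_0+\sum_ic_ix_i$, put
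\[
L^t=c_0t+\sum_ic_iX_i,\qquad L^b=c_0b+\sum_ic_iY_i .
\]
Let $(u_1,v_1),\dots,(u_r,v_r)$, with $r=3k+\ell$, be the following
pairs of elements of $\Gamma_0$:
\begin{itemize}
\item for each $i$, the pairs $(t,X_i)$, $(b,Y_i)$ and
  $(t+b,\,X_i+Y_i)$;
\item for each equation~\eqref{E:system}, the pair
  $(t+L_1^b,\;L_2^t+L_3^b)$.
\end{itemize}
We number them so that $(u_r,v_r)=(t,\,Y_1-ab)$ comes from the last
equation. Call a homomorphism $\varphi\colon\Gamma_0\to\Z^2$
\df{admissible} if $\varphi(t)=(1,0)$, $\varphi(b)=(0,1)$ and
$\det(\varphi(u_j),\varphi(v_j))=0$ for all $j$.

\begin{lemma}\label{L:vectors}
The system $I_a$ has an integer solution if and only if there is an
admissible homomorphism. If $\varphi$ is admissible, then
$\varphi(v_j)$ is an integer multiple of $\varphi(u_j)$ for every $j$.
\end{lemma}

\begin{proof}
Suppose that $\varphi(t)=(1,0)$ and $\varphi(b)=(0,1)$. The three
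determinants attached to the index $i$ vanish if and only if
$\varphi(X_i)=(x_i,0)$ and $\varphi(Y_i)=(0,x_i)$ for some integer
$x_i$. When this holds for all $i$, the pair attached to an
equation~\eqref{E:system} is sent to $(1,L_1(x))$ and
$(L_2(x),L_3(x))$. Its determinant is $L_3(x)-L_1(x)L_2(x)$. This
proves the first assertion. The second holds because each
$\varphi(u_j)$ has a coordinate equal to $1$.
\end{proof}

\textbf{Second stage.} We need a form with two prescribed isotropic
subspaces and no other large ones. It is provided by a dimension count
of the kind used by Buhler, Gupta and Harris~\cite{BGH} for systems of
$2$-forms.

\begin{lemma}\label{L:generic}
Let $d\ge0$. For every sufficiently large $n$ there is an alternating
$4$-form $\nu$ with integer coefficients on $E\oplus E'$, where
$E=E'=\Q^n$, with the following properties. The subspaces $E$ and $E'$
are isotropic, and every isotropic subspace of dimension at least
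$n-d$ is contained in one of them.
\end{lemma}

\begin{proof}
We extend scalars to $\C$. Let $\mathcal F$ be the vector space of all
alternating $4$-forms vanishing on $E$ and on $E'$. Call a subspace
\emph{mixed} if it lies neither in $E$ nor in $E'$. A mixed subspace
contains a vector outside $E\cup E'$. So if it has dimension at least
$n-d\ge1$, it contains a mixed subspace of dimension exactly $n-d$. It
suffices to find an integer point of $\mathcal F$ that vanishes on no
mixed subspace of this dimension.

Let $U$ be such a subspace, and let $i$ and $j$ be the ranks of its
projections to $E$ and $E'$. Then $i,j\ge1$ and $i+j\ge n-d$. We treat
the case $i\ge j$, the other being symmetric, so that $i\ge(n-d)/2$.

Let $R,S\subseteq U^*$ be the images of $E^*$ and $E'^*$. They have
dimensions $i$ and $j$. Choose a basis of $U^*=R+S$ containing a basis
of $R$ and a basis of $S$. The image of the restriction map
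$\mathcal F\to\Lambda^4U^*$ contains the wedge product of any basis
vector in $S$ with any three other basis vectors in $R$. A set of four
basis vectors arises in this way at most four times. Hence the forms
vanishing on $U$ have codimension at least
$\frac j4\binom{i-1}{3}$ in $\mathcal F$.

On the other hand, $U$ lies in $E\oplus J$ for some subspace
$J\subseteq E'$ of dimension $j$. So the subspaces $U$ with given $i$
and $j$ form a variety of dimension at most
\[
j(n-j)+(n-d)(j+d)\le jn(d+2).
\]
For large $n$ we have $\frac14\binom{i-1}{3}>n(d+2)$ whenever
$i\ge(n-d)/2$. Then, for each of the finitely many pairs $(i,j)$, the
variety of pairs $(U,\nu)$ with $\nu|_U=0$ has dimension less than
$\dim\mathcal F$. The forms to be avoided thus lie in a proper
algebraic subset of $\mathcal F$. The integer points of $\mathcal F$
are Zariski dense, so one of them lies outside this subset.
\end{proof}

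Put $d=2k+r+3$, and fix $n>d$ and $\nu$ as in Lemma~\ref{L:generic}.
These choices do not depend on $a$. Let $P$ be a set of $n$ symbols
that includes $t$, $b$ and new symbols $q,p_1,\dots,p_r$. Let $Q$ be a
set of $n$ further symbols. Let $\Gamma$ be the free abelian group
with basis
\[
\{X_1,\dots,X_k,Y_1,\dots,Y_k\}\cup P\cup Q .
\]
It contains $\Gamma_0$ and has rank $N=2k+2n$.

We identify the coordinates of $E$ with $P$ and those of $E'$ with
$Q$, so that $\nu\in\Lambda^4\Gamma$. Since $E$ and $E'$ are
isotropic, each monomial of $\nu$ involves an element of $P$ and an
element of $Q$. Define
\begin{equation}\label{E:form}
\mu=\nu+\lambda,\qquad\text{where}\qquad
\lambda=\sum_{j=1}^r v_j\wedge p_j\wedge u_j\wedge q .
\end{equation}
The form $\lambda$ involves only the $d$ basis elements $X_i$, $Y_i$,
$t$, $b$, $q$ and $p_j$.

We write $\mu$ as a sum of terms $g_1\wedge g_2\wedge g_3\wedge g_4$
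and record the \df{quadruples} $(g_1,g_2,g_3,g_4)$ in a list. Each
monomial of $\nu$ is written so that $g_1$ is an integer multiple of
an element of $Q$ and $g_2\in P$. These quadruples come first. They
are followed by $(v_j,p_j,u_j,q)$ for $j=1,\dots,r$.

\medskip
\textbf{Third stage.} A \df{marked manifold} is a closed connected
spin $4$-manifold together with an identification of its fundamental
group with $\Gamma$. Its first cohomology group is then
$V=\Hom(\Gamma,\Z)$.

Let $W$ be the connected sum of $N$ copies of $S^1\times S^3$, with
any spin structure. Its fundamental group is free, and we label its
standard generators by the basis of $\Gamma$. Perform spin surgery on
the $\binom N2$ commutators of these generators, and then on
$\binom N2$ null-homotopic circles. The result is a marked manifold
$W_\Gamma$. The null-homotopic circles will let us change the
presentation of $\Gamma$ later. This device is due to
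Markov~\cite{Markov}.

Given a marked manifold $M$ and a quadruple $g=(g_1,g_2,g_3,g_4)$ of
elements of $\Gamma$, let $M[g]$ be the result of spin surgery in
$M\#T^4$ on four circles representing
\[
e_1g_1^{-1},\ e_2g_2^{-1},\ e_3g_3^{-1},\ e_4g_4^{-1}
\ \in\ \pi_1(M\#T^4)=\Gamma*\Z^4 .
\]
Since $\Gamma$ is abelian, the quotient of $\Gamma*\Z^4$ by these
relators is $\Gamma$. So $M[g]$ is again a marked manifold. We define
$M_a$ by starting from $W_\Gamma$ and applying this operation for each
quadruple in our list.

\begin{lemma}\label{L:compute}
From $a$ one can compute triangulations of two closed connected
$4$-manifolds, one of which is $M_a$. Both are spin, and have
signature zero, fundamental group $\Gamma$ and cup form $\mu$.
\end{lemma}

\begin{proof}
Only one circle in the whole construction depends on $a$, namely
$e_1v_r^{-1}$ in the last operation, where $v_r=Y_1-ab$. Let $M'$ be
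the manifold obtained by carrying out everything except the surgery on
this circle. It does not depend on $a$. We fix once and for all a
triangulation of $M'$, and based edge loops representing $e_1$, $Y_1$
and $b$. Given $a$, we represent $e_1v_r^{-1}$ by an embedded loop in
a subdivision and perform surgery on it with each of the two framings.
Surgery on a circle can be carried out effectively on triangulations,
as in the proof of Markov's theorem (see~\cite{FHK}). One of the two
results is $M_a$. We do not need to know which.

The fundamental group does not depend on the framing. The circle is
nonzero in $H_1(M';\Z/2)$, because $e_1$ occurs in no other relator.
So either framing is the spin framing for a suitable spin structure on
$M'$, and both results are spin. They are oriented bordant to a
connected sum of copies of $S^1\times S^3$ and $T^4$, so their
signature is zero.

To compute the cup form, consider the trace of the surgeries leading
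from $M\#T^4$ to $M[g]$, with any framings. Its fundamental group is
$\Gamma$, so all classes $\alpha_1,\dots,\alpha_4\in V$ extend over
it. Their product therefore takes the same value on its two ends. On
the summand $T^4$ we have $\alpha_i(e_j)=\alpha_i(g_j)$. Hence
\[
\mu_{M[g]}=\mu_M+g_1\wedge g_2\wedge g_3\wedge g_4 .
\]
The same argument gives $\mu_{W_\Gamma}=\mu_W=0$. Summing over the
list gives $\mu$.
\end{proof}

\subsection{From an embedding to a solution}\label{S:sound}

This direction uses nothing about the manifold except its cup form.

\begin{proposition}\label{P:sound}
Let $M$ be a closed connected $4$-manifold with $H^1(M)=V$ and cup
form $\mu$. If $M$ has a topological embedding in $S^5$, then $I_a$
has an integer solution.
\end{proposition}

We first recall the classical obstruction, in a form that allows wild
embeddings.

\begin{lemma}\label{L:split}
If a closed connected oriented $4$-manifold $M$ has a topological
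embedding in $S^5$, then $H^1(M)$ is the direct sum of two subgroups
that are isotropic for $\mu_M$.
\end{lemma}

\begin{proof}
By Alexander duality, $S^5\setminus M$ has two components $O_1$ and
$O_2$. The sets $C_i=S^5\setminus O_i$ are compact, with union $S^5$
and intersection $M$. The Mayer--Vietoris sequence in \v{C}ech
cohomology shows that restriction gives an isomorphism
$\check H^1(C_1)\oplus\check H^1(C_2)\to H^1(M)$. By Alexander duality
again, $\check H^4(C_i)\cong\widetilde H_0(O_i)=0$. So the product of
any four classes coming from $C_i$ is zero.
\end{proof}

The generic part of $\mu$ now determines how the two summands behave
on $P$ and $Q$.

\begin{lemma}\label{L:rigid}
Suppose that $V=V_1\oplus V_2$, where both summands are isotropic for
$\mu$. After exchanging the summands if necessary, every element of
$V_1$ vanishes on $P$ and every element of $V_2$ vanishes on $Q$.
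\end{lemma}

\begin{proof}
Let $\pi\colon V\otimes\Q\to E\oplus E'$ be the map that records the
values on $P$ and on $Q$. It is onto, and its kernel has dimension
$2k$.

We claim that if $U\subseteq V\otimes\Q$ is isotropic for $\mu$ and
$\dim U\ge n$, then $\pi(U)$ lies in $E$ or in $E'$. Let
$U_0\subseteq U$ consist of the elements that vanish on the $d$ basis
elements involved in $\lambda$. Then $\dim U_0\ge n-d>0$. These basis
elements include all the $X_i$ and $Y_i$, so $\pi$ is injective on
$U_0$. Let $w\in U$. The form $\lambda$ vanishes as soon as one of its
arguments is in $U_0$, so it vanishes on $U_0+\Q w$. Hence so does
$\nu=\mu-\lambda$. By Lemma~\ref{L:generic}, the subspace
$\pi(U_0)+\Q\pi(w)$ lies in $E$ or in $E'$. Since $\pi(U_0)\neq0$,
which of the two occurs does not depend on $w$. This proves the claim.

The rank of $V$ is $2n+2k$, so one of the summands has rank at least
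$n$. By the claim its image lies in $E$ or in $E'$, so its rank is at
most $n+2k$. The other summand then has rank at least $n$, and the
claim applies to it too. The two images span $E\oplus E'$, so one lies
in $E'$ and the other in $E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:sound}]
Take $V_1$ and $V_2$ as in Lemmas~\ref{L:split} and~\ref{L:rigid}. We
have $V=V_1\oplus V_2$ over the integers, and $V_1$ vanishes on $P$.
So for each $p\in P$ there is an integral class $\beta_p\in V_2$ that
takes the value $1$ on $p$ and $0$ on the other elements of $P$. Let
\[
\varphi=(\beta_t,\beta_b)|_{\Gamma_0}\colon\Gamma_0\to\Z^2 .
\]
Then $\varphi(t)=(1,0)$ and $\varphi(b)=(0,1)$.

Each monomial of $\nu$ involves an element of $Q$, so $\nu$ vanishes
on $V_2$. Since $\mu$ vanishes there too, so does $\lambda$. We
evaluate $\lambda$ on $(\beta_t,\beta_b,\beta_{p_j},\beta_q)$. The
terms of~\eqref{E:form} with index $j'\ne j$ contribute nothing,
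because all four classes vanish on $p_{j'}$. In the determinant of the
remaining term, the columns of $p_j$ and $q$ are the third and fourth
unit vectors. Therefore
\[
0=\lambda(\beta_t,\beta_b,\beta_{p_j},\beta_q)
=\pm\det(\varphi(u_j),\varphi(v_j))
\]
for every $j$. So $\varphi$ is admissible, and $I_a$ has a solution by
Lemma~\ref{L:vectors}.
\end{proof}

\subsection{From a solution to an embedding}\label{S:complete}

We now turn to the geometric half of the reduction.

\begin{proposition}\label{P:complete}
If $I_a$ has an integer solution, then $M_a$ embeds smoothly in $S^5$.
\end{proposition}

\subparagraph*{Plan of the proof.}
Let $\Gamma=\Gamma_A\oplus\Gamma_B$ be a direct sum decomposition. We
say that a marked manifold has an embedding of \df{type}
$(\Gamma_A,\Gamma_B)$ if it embeds smoothly in $S^5$ as a spin
manifold, in such a way that the elements of $\Gamma_A$ die in the
side $A$ and those of $\Gamma_B$ die in the side $B$.

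We carry out the construction of $M_a$ inside $S^5$, keeping the type
fixed. A spin surgery can be done there whenever its circle dies in
one of the sides (Lemma~\ref{L:ambient}). It follows that $W_\Gamma$
has embeddings of every type (Lemma~\ref{L:base}). Next, the operation
$M\mapsto M[g]$ can be done inside $S^5$ if $g_2$ dies in $A$ and
$g_1$ becomes a multiple of $g_3$ in $B$ (Lemma~\ref{L:torus}).
Finally, a solution of $I_a$ gives one decomposition of $\Gamma$ for
which this condition holds for all our quadruples.

\subparagraph*{Three lemmas on hypersurfaces.}
The first lemma is the standard ambient surgery construction.

\begin{lemma}\label{L:ambient}
Let $M\subset S^5$ be a closed connected smooth hypersurface with
sides $A$ and $B$, and let $\gamma\subset M$ be an embedded circle
that dies in one of them. Then the result of spin surgery on $\gamma$
embeds in $S^5$ as a spin manifold. A loop of $M$ away from $\gamma$
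that dies in $A$, or in $B$, also dies in the corresponding side of
the new embedding.
\end{lemma}

\begin{proof}
Suppose that $\gamma$ dies in $A$, the other case being the same.
Since $2+2<5$, it bounds a smooth properly embedded disk
$\Delta\subset A$. Let $\Delta\times D^3$ be a tubular neighborhood of
$\Delta$. Remove it from $A$ and add it to $B$, smoothing the corners.
The common boundary of the new sides $A'$ and $B'$ is obtained from
$M$ by surgery on $\gamma$. The trace of this surgery is the union of
a collar of $M$ with $\Delta\times D^3$. It is a codimension zero
submanifold of $S^5$, so the spin structure of $M$ extends over it.
The surgery is therefore the spin surgery, and the new spin structure
is the one induced by $S^5$.

The disk has codimension three, so $\pi_1(A')\to\pi_1(A)$ is an
isomorphism. Also $B\subset B'$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{L:base}
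For every decomposition $\Gamma=\Gamma_A\oplus\Gamma_B$, the marked
manifold $W_\Gamma$ has an embedding of type $(\Gamma_A,\Gamma_B)$.
\end{lemma}

\begin{proof}
Every automorphism of $\Z^N$ lifts to the free group of rank $N$. So
$\pi_1(W)$ has a basis $z_1,\dots,z_N$ whose image in $\Gamma$ is a
basis of $\Gamma_A$ followed by a basis of $\Gamma_B$.

Nielsen transformations are realized by orientation-preserving
diffeomorphisms of the handlebody $\natural_N(S^1\times D^4)$, which
slide, permute or reverse its $1$-handles. Twisting one handle by the
nontrivial loop of rotations of $D^4$ acts trivially on the
fundamental group, and changes the spin structure by the class dual to
that handle. These diffeomorphisms restrict to the boundary $W$. Hence
we can identify $W$ with a connected sum of copies of $S^1\times S^3$
so that the $z_i$ are the circle factors, and so that the spin
structure of $W$ corresponds to any prescribed one.

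The decomposition $S^5=(S^1\times D^4)\cup(D^2\times S^3)$ embeds
$S^1\times S^3$ with its circle factor dying in one side, and we may
call that side $A$ or $B$ as we wish. Take the connected sum of $N$
such embeddings, matching sides with the same name. By the previous
paragraph, this embeds $W$ as a spin manifold so that $z_i$ dies in
$A$ if its image lies in $\Gamma_A$, and in $B$ otherwise.

Each commutator $[z_i,z_j]$, $i<j$, dies in the side where $z_i$ dies.
By Lemma~\ref{L:ambient} we can perform spin surgery on all of them
inside $S^5$. The fundamental group is now $\Gamma$. So the
commutators of the standard generators have become null-homotopic, and
we can perform spin surgery on them inside $S^5$ as well. We obtain a
marked manifold with an embedding of type $(\Gamma_A,\Gamma_B)$.

To identify this manifold, perform the two families of surgeries in
the opposite order. After surgery on the standard commutators, the
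$\binom N2$ circles $[z_i,z_j]$ are null-homotopic. So the marked
manifold is $W_\Gamma$.
\end{proof}

\begin{lemma}\label{L:torus}
Let $M$ be a marked manifold with an embedding of type
$(\Gamma_A,\Gamma_B)$. Let $g$ be a quadruple such that
$g_2\in\Gamma_A$ and $g_1-mg_3\in\Gamma_B$ for some integer $m$. Then
$M[g]$ has an embedding of type $(\Gamma_A,\Gamma_B)$.
\end{lemma}

\begin{proof}
\emph{Placing the torus.} The images of $g_3$ and $g_4$ in $\pi_1(B)$
commute, so there is a map $T^2\to B$ sending the two standard
generators to them. By general position it is homotopic to a smooth
embedding in the interior of $B$. The homotopy provides a path
$\omega$ from the base point of $M$ to that of $T^2$. The normal
bundle of this $T^2$ has rank three and is stably trivial, so it is
trivial. Let $U=D^3\times T^2$ be a tubular neighborhood in the
interior of $B$.

Let $H$ be an unknotted solid torus in the interior of $D^3$. Its
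meridian bounds a disk in $H$, and its longitude bounds a disk in the
closure of $D^3\setminus H$. Identify $T^4$ linearly with
$\partial H\times T^2$ so that
\begin{itemize}
\item the longitude of $H$ is $e_1-me_3$,
\item the meridian of $H$ is $\pm e_2$,
\item the two generators of $T^2$ are $e_3$ and $e_4$.
\end{itemize}
We choose the sign so that $T^4$ is oriented as the boundary of
$H\times T^2$.

\emph{The spin structure.} Let $\sigma'$ be the spin structure that
$S^5$ induces on $T^4$. The constant normal framings of the longitude
and of the meridian in $T^4$ extend to normal framings, in $S^5$, of
the two disks just mentioned. Hence
$\sigma'(e_1-me_3)=\sigma'(e_2)=1$. If we change the trivialization of
$U$ by a map $T^2\to SO(3)$, then $\sigma'(e_3)$ and $\sigma'(e_4)$
change by the values of the induced homomorphism
$\pi_1(T^2)\to\pi_1(SO(3))=\Z/2$. Every such homomorphism is induced
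by a map. So we can choose the trivialization to make
$\sigma'(e_3)=\sigma'(e_4)=0$. Then $\sigma'(e_1)=1$, whatever the
value of $m$, and $\sigma'$ is the structure~\eqref{E:spin}.

\emph{The connected sum.} Choose an embedded arc that follows $\omega$
from $M$ to $\partial U$, and then continues to $\partial H\times T^2$
inside one fiber $D^3$. Joining $M$ and $T^4$ by a thin tube around
this arc embeds $M\#T^4$ as a spin manifold. Its side $A_1$ is the
union of $A$, the solid tube and $H\times T^2$. Let $B_1$ be the other
side.

Removing a neighborhood of an arc from a $5$-manifold does not change
the fundamental group, so we may compute $\pi_1(B_1)$ in
$B\setminus\operatorname{int}(H\times T^2)$. This space contains
$B\setminus\operatorname{int}U$. Since $T^2$ has codimension three,
$\pi_1(B\setminus\operatorname{int}U)\to\pi_1(B)$ is an isomorphism.
We draw two conclusions. First, the elements of $\Gamma_B$ die in
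$B_1$. Second, the loops $e_3$ and $e_4$ can be pushed out to
$\partial U$ without entering $H\times T^2$, so $e_3=g_3$ and
$e_4=g_4$ in $\pi_1(B_1)$.

\emph{The surgeries.} The longitude of $H$ dies in $B_1$, and so does
$g_1-mg_3$. In multiplicative notation this gives
\[
e_1=e_3^{\,m}=g_3^{\,m}=g_1\quad\text{in }\pi_1(B_1).
\]
So $e_1g_1^{-1}$, $e_3g_3^{-1}$ and $e_4g_4^{-1}$ all die in $B_1$.
The loop $e_2$ dies in $H\times T^2\subset A_1$, and the elements of
$\Gamma_A$, among them $g_2$, die in $A\subset A_1$. So $e_2g_2^{-1}$
dies in $A_1$. Four applications of Lemma~\ref{L:ambient} now give an
embedding of $M[g]$ of type $(\Gamma_A,\Gamma_B)$.
\end{proof}

\subparagraph*{End of the proof.}

\begin{proof}[Proof of Proposition~\ref{P:complete}]
By Lemma~\ref{L:vectors} there is an admissible homomorphism
$\varphi$. Since $\varphi$ sends $t,b$ to a basis of $\Z^2$, we have
$\Gamma_0=\Z t\oplus\Z b\oplus\ker\varphi$. Let $\Gamma_A$ be
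generated by $P$, and let $\Gamma_B$ be generated by $Q$ and
$\ker\varphi$. Then $\Gamma=\Gamma_A\oplus\Gamma_B$.

We check the hypothesis of Lemma~\ref{L:torus} for every quadruple in
our list. In all of them $g_2\in P\subset\Gamma_A$. For a quadruple
coming from $\nu$, the element $g_1$ is a multiple of an element of
$Q$, and we take $m=0$. For $(v_j,p_j,u_j,q)$, Lemma~\ref{L:vectors}
gives an integer $m$ with $v_j-mu_j\in\ker\varphi\subset\Gamma_B$.

We start from the embedding of $W_\Gamma$ given by Lemma~\ref{L:base}
and apply Lemma~\ref{L:torus} once for each quadruple. The result is a
smooth embedding of $M_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Given $a$, compute the two manifolds of Lemma~\ref{L:compute}. They
are spin, with signature zero and fundamental group $\Z^N$, and $N$
does not depend on $a$. If $I_a$ has a solution, then one of them
embeds smoothly in $\R^5$ by Proposition~\ref{P:complete}, and so it
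also has a locally flat PL embedding. If $I_a$ has no solution, then
neither has even a topological embedding, by
Proposition~\ref{P:sound}. An algorithm for any of the four versions
of the problem, applied to both manifolds, would therefore decide
whether $I_a$ has a solution. This is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:size}]
There are finitely many combinatorial types of complexes with at most
$f(s)$ simplices. For each of them, the existence of a subdivision of
$M$ of this type, together with a linear embedding of it in $\R^5$, is
a first-order statement about the real numbers. Such statements are
decidable by Tarski's theorem. So a computable $f$ would give an
algorithm for PL embeddability, contradicting Theorem~\ref{T:main}.
\end{proof}

\textbf{Remark:} Lemma~\ref{L:split} holds, with the same proof, in
any integral homology $5$-sphere, and connected sum with
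$S^2\times S^2$ does not change the cup form. So the problem stays
undecidable if one allows any homology sphere as the target, or any
number of such stabilizations of $M$. The rank $N$ given by the proof
is large, since it depends on a universal Diophantine equation, and we
have not tried to find the least rank for which
Theorem~\ref{T:main} holds.

\end{document}
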